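\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Lie}{\operatorname{coLie}}
\newcommand{\Harr}{\operatorname{Harr}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Inn}{\mathbf{Inn}}

\begin{document}

\title{The stable rank spectral sequence of a global field}
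\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine every page and every differential of the rational stable rank
  spectral sequence of a global field. Each page consists of some $K$-groups
  together with an explicit cofree Lie coalgebra. For number fields this gives a
  complete comparison between the rows of the spectral sequence and motivic
  complexes. The filtration on the abutment is the weight filtration, but the
  cohomology of the rows is exponentially larger than motivic cohomology. It
  follows that for no field of characteristic zero does the spectral sequence
  degenerate at a finite page. For inner product spaces over the real algebraic
  numbers we show that the optimal vanishing line has slope $4/3$.
\end{abstract}

\maketitle

\section*{Introduction}

Quillen filtered the $Q$-construction by rank in order to prove that the
$K$-groups of number rings are finitely generated \cite{Qui73}. Rognes
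\cite{Rog92} constructed a rank filtration of the whole $K$-theory spectrum. He
later proposed that for a field $F$ the rows of the resulting spectral sequence
should be the motivic complexes of $F$ (see \cite{Rog21}). In rational form this
is the \emph{stable rank conjecture}: from $E^2$ onward the rank spectral sequence
should be the motivic spectral sequence, and so should collapse. The rows vanish in
the required range by \cite{GKRW-inf,MPW}, so the conjecture would have implied
Beilinson--Soul\'e vanishing.

Campbell and Zakharevich \cite{CZ} built a stable rank filtration on the $K$-theory
of a symmetric monoidal category, using its $\Gamma$-space. They wrote down the
spectral sequences for vector spaces and for inner product spaces, and asked how the
rows of the former are related to Rognes's rows and to motivic complexes. For
infinite fields the two rank spectral sequences are rationally isomorphic
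\cite[Appendix A]{KS}, so it is the comparison with motivic complexes that remains.

Two recent papers address this comparison for number fields, both starting from the
work of Borel and Yang \cite{BY}. Kupers, Rudenko and Sierra \cite{KRS-num} computed
the line of the $E^1$-page in rank $n$ and degree $2n-1$, which is the Goncharov Lie
coalgebra of \cite{KRS-gon}. Kupers and Sierra \cite{KS} found a nonzero $d^2$ with
target in rank $2$ and degree $6$ when $F$ has at least two complex places. This
disproved the stable rank conjecture, and left open what the spectral sequence
actually is.

We answer this for all global fields. Put $V_i = K_{2i-1}(F)\otimes\C$, placed in
degree $2i-1$. Give a monomial in the exterior algebra on $V=\bigoplus_{i\ge 1} V_i$
the rank equal to the \emph{largest} $i$ such that one of its factors lies in $V_i$.
Write $\Lie(W)$ for the shifted cofree Lie coalgebra on $W$, which is spanned by
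words $[a_1|\cdots|a_k]$ with letters in $W$. The rank of a word is the \emph{sum} of
the ranks of its letters.

\begin{maintheorem}[See Theorem~\ref{thm:global}] \label{main:A}
  Let $F$ be a global field. For every $r\geq 1$ the stable rank spectral sequence
  of $F$ satisfies
  \[E^r(F)\otimes\C \;\cong\; \C\sigma \,\oplus\, V_{<r} \,\oplus\,
    \Lie\big(\Lambda^+V_{\geq r}\big),\]
  where $\sigma$ has rank $1$ and degree $0$. The differential $d^r$ vanishes on the
  first two summands. On the third it is the signed sum of all ways of multiplying
  two adjacent letters, the smaller of whose ranks is exactly $r$.
\end{maintheorem}

Let $\Gamma_F(w)$ be the row which was conjectured to be the motivic complex of weight
$w$ (Definition~\ref{def:rows}). For a number field and $w\ge2$, rational motivic
cohomology is $K_{2w-1}(F)_\Q$ in degree $1$ and zero in other degrees. The rows behave
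as follows.

\begin{maintheorem}[See Corollary~\ref{cor:rows}] \label{main:B}
  Let $F$ be a number field and $w\geq 2$.
  \begin{enumerate}
  \item Every nonzero element of $K_{2w-1}(F)_\Q$ has stable rank exactly $w$, as the
    stable rank conjecture predicts.
  \item $H^1(\Gamma_F(w))\otimes\C$ is the weight $w$ part of the cofree Lie coalgebra
    on $V_2, V_3,\ldots$.
  \item $H^i(\Gamma_F(w))=0$ for $i\leq 0$ and for $i=2,3$. For every sufficiently
    large $i$ it is nonzero for infinitely many $w$.
  \end{enumerate}
\end{maintheorem}

The classes in Theorem~\ref{main:A} survive every extension of the field. The conjecture
therefore cannot be repaired by passing to a later page.

\begin{maintheorem}[See Theorem~\ref{thm:char0}] \label{main:C}
  Let $F$ be any field of characteristic zero. In its rational stable rank spectral
  sequence $d^r\neq 0$ for every odd $r$. If $F$ contains a number field which is not
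  totally real, then $d^r\neq 0$ for every $r\geq 1$.
\end{maintheorem}

For inner product spaces, the spectral sequence in \cite[Section 4.2]{CZ} is stated to
vanish below the diagonal. In our indexing this means $E^1_{n,d}=0$ for $d<2n-2$. We show
that this fails by a linear amount, and we find the correct line for the smallest real
closed field.

\begin{maintheorem}[See Theorem~\ref{thm:inn}] \label{main:D}
  For every real closed field $k$ and every $m\geq 1$ we have
  $E^1_{3m,4m-1}(\Inn_k)\neq 0$. If $k$ is the field of real algebraic numbers, then
  $E^1_{n,d}(\Inn_k)=0$ whenever $n\geq 2$ and $d<\frac43 n-1$.
\end{maintheorem}

The arithmetic input consists of the theorems of Borel--Yang and Harder. The observation
that for number fields the algebra $\bigoplus_n H_*(GL_n(F))$ behaves modulo stabilization
like an algebra with trivial multiplication is due to Kupers, Rudenko and Sierra, who use
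it in a range of degrees. We add two things. The first is a formality theorem for the
\emph{filtered} $\Gamma$-space, valid in all degrees. The second is a computation of the
spectral sequence of the formal model.

These results do not settle the deepest problems about the rank filtration. The method
needs the homology of the groups as input, so it does not identify the abutment filtration
for a general field, and it says nothing about Beilinson--Soul\'e vanishing. It also does
not address Rognes's connectivity conjecture for $\Z$, which is left open by the
counterexamples of \cite{BMP}.

\subsection*{Organization}
Section~\ref{sec:harrison} is pure algebra, and computes the spectral sequence of a
filtered Harrison complex. Section~\ref{sec:model} shows that the rank filtration of a
global field is modelled by this complex. Section~\ref{sec:applications} deduces the four
theorems above.

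\subsection*{Notation and conventions}
The coefficient field $\K$ is $\Q$ or $\C$. Vector spaces carry a homological
\emph{degree} $d$, which governs signs, and often a \emph{rank} $n$, which does not.
Algebras are graded-commutative. We write $\Lambda W$ for the free algebra on $W$, and
$\Lambda^+W$ for its augmentation ideal.

Spectral sequences are indexed by rank and degree, so that
$d^r\colon E^r_{n,d}\to E^r_{n-r,d-1}$. The coordinates of \cite{CZ} are
$(s,t)=(n-1,d-n+1)$.

For a finite pointed set $S$, the set $S^\circ$ is the complement of the basepoint. All
groups are discrete unless continuous cohomology is specified.

\section{Filtered Harrison complexes} \label{sec:harrison}

\subsection{Basic definitions}

\begin{definition}
  For a graded vector space $W$, let $\Lie(W)$ be the quotient of
  $\bigoplus_{k\geq1}(W[1])^{\otimes k}$ by the span of the shuffle products, shifted
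  down by one. The word $[a_1|\cdots|a_k]$ has degree $k-1+\sum_j\deg a_j$.

  Let $A$ be an augmented algebra, possibly with a differential, and let $\bar A$ be its
  augmentation ideal. The \emph{Harrison complex} $\Harr(A)$ is $\Lie(\bar A)$ with the
  internal differential plus the bar differential
  \[[a_1|\cdots|a_k]\longmapsto \sum_j\pm[a_1|\cdots|a_ja_{j+1}|\cdots|a_k].\]
\end{definition}

In characteristic zero $\Harr(A)$ computes the indecomposables of a cofibrant resolution of
$A$; see \cite{Qui70} and \cite[Sections 3.5 and 4.2]{Loday}. We use the following standard
consequences.
\begin{itemize}
\item[(H1)] The inclusion $W\to\Harr(\Lambda W)$ is a quasi-isomorphism.
\item[(H2)] If $B\to A$ is a flat map of augmented algebras, then
  $\Harr(B)\to\Harr(A)\to\Harr(A\otimes_B\K)$ is a cofiber sequence. In particular
  $\Harr(B)\oplus\Harr(B')\to\Harr(B\otimes B')$ is a quasi-isomorphism.
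\end{itemize}

An increasing multiplicative filtration on $A$ with $F_0A=\K$ induces a filtration on
$\Harr(A)$, whose associated graded is $\Harr(\operatorname{gr}A)$.

\subsection{The height filtration}

Fix vector spaces $V_i$ for $i\geq1$, with $V_i$ concentrated in degree $2i-1$, and let $V$
be their sum.

\begin{definition}
  The \emph{height filtration} on $\Lambda V$ is $F_n\Lambda V=\Lambda V_{\leq n}$. We split
  it by giving $\Lambda V_{<n}\otimes\Lambda^+V_n$ rank $n$.
\end{definition}

If $a$ and $b$ have ranks $p$ and $q$, then $ab$ has rank $\max(p,q)$. Thus the filtration is
multiplicative, and multiplying two adjacent letters lowers the rank of a word by $\min(p,q)$.
Accordingly the differential of $\Harr(\Lambda V)$ is a sum $\sum_{j\geq1}\partial_j$, where
$\partial_j$ collects the terms with $\min(p,q)=j$. The subspace of shuffle products is
homogeneous for rank, so each $\partial_j$ is well defined.

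\begin{theorem} \label{thm:height}
  For each $r\geq1$, the spectral sequence of $\Harr(\Lambda V)$ with the height filtration
  has
  \[E^r\cong V_{<r}\oplus\Lie(\Lambda^+V_{\geq r}), \qquad d^r=0\oplus\partial_r,\]
  naturally in $V$. It converges to $V$, and $V_i$ is detected in rank $i$.
\end{theorem}

\begin{proof}
  Let $C_r=\Harr(\Lambda V_{\geq r})$. All of its letters have rank at least $r$, so its
  differential is $\sum_{j\geq r}\partial_j$. Hence $E^r(C_r)=C_r$ and $d^r=\partial_r$.

  Let $B$ be the algebra $\K\oplus\Lambda^+V_{>r}$ in which any two elements of the
  augmentation ideal have product zero. Consider the identification of vector spaces
  \[\Lambda V_r\otimes B\cong\Lambda V_{\geq r}.\]
  The product on the left agrees with the product on the right when one of the two factors has
  rank $r$, and it vanishes when both factors have larger rank. Therefore
  $(C_r,\partial_r)=\Harr(\Lambda V_r\otimes B)$. The differential of $\Harr(B)$ is zero, so
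  (H1) and (H2) show that the inclusion
  \[V_r\oplus\Lie(\Lambda^+V_{>r})\longrightarrow (C_r,\partial_r)\]
  is a quasi-isomorphism.

  Now $\Lie(\Lambda^+V_{>r})=E^{r+1}(C_{r+1})$. So we have shown that the filtered chain map
  $V_r\oplus C_{r+1}\to C_r$ is an isomorphism on $E^{r+1}$, and therefore on all later pages.
  By induction on $r$, the filtered chain map $V_{<r}\oplus C_r\to C_1$ is an isomorphism on
  $E^r$ and on all later pages. This gives the formula.

  The filtration is exhaustive and bounded below, so the spectral sequence converges. In rank
  $n$ the second summand vanishes once $r>n$, so $E^\infty=V$.
\end{proof}

\begin{corollary} \label{cor:height}
  In the spectral sequence of Theorem~\ref{thm:height}:
  \begin{enumerate}
  \item $d^r\neq0$ if and only if $V_r\neq0$ and $\dim V_{\geq r}\geq2$;
  \item a degree-preserving injection $V\to V'$ induces an injection on every page.
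  \end{enumerate}
\end{corollary}

\begin{proof}
  If $x\in V_r$ and $y\in V_{\geq r}$ are homogeneous and linearly independent, then
  $\partial_r[x|y]=\pm[xy]\neq0$. If $V_r=0$ then no letter has rank $r$. If $V_{\geq r}$ is
  one-dimensional then all products of letters vanish. This proves (1). For (2), a graded
  retraction $V'\to V$ induces a retraction of filtered complexes.
\end{proof}

\subsection{Adding the stabilization class}

\begin{definition} \label{def:rees}
  Let
  \[A(V)=\bigoplus_{n\geq0}\sigma^n\,\Lambda V_{\leq n}\;\subseteq\;\Lambda V[\sigma],\]
  where $\sigma$ has degree $0$ and the $n$-th summand has rank $n$. We filter $A(V)$ by rank,
  and augment it by $\epsilon(\sigma)=1$ and $\epsilon(V)=0$.
\end{definition}

\begin{lemma} \label{lem:sigma}
  From $E^1$ onward, the spectral sequence of $\Harr(A(V))$ is the direct sum of the spectral
  sequence of Theorem~\ref{thm:height} and one permanent cycle $\sigma$ in rank $1$ and degree
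  $0$.
\end{lemma}

\begin{proof}
  Setting $V=0$ and setting $\sigma=1$ give filtered maps of augmented algebras
  $A(V)\to\K[\sigma]$ and $A(V)\to\Lambda V$. They induce a filtered map
  \[\Harr(A(V))\longrightarrow\Harr(\K[\sigma])\oplus\Harr(\Lambda V).\]
  The associated graded of $A(V)$ is $A(V)$ itself, now augmented by $\sigma\mapsto0$. The
  associated graded of $\Lambda V$ is $A(V)/\sigma$. Since $A(V)$ is free over $\K[\sigma]$, (H2)
  gives a cofiber sequence
  \[\Harr(\K[\sigma])\to\Harr(A(V))\to\Harr(A(V)/\sigma)\]
  for the graded augmentations. It is split by $A(V)\to\K[\sigma]$. So the filtered map above is
  an isomorphism on $E^1$. By (H1), the $E^1$-page of its first summand is $\K\sigma$.
\end{proof}

\section{A chain model for the rank filtration} \label{sec:model}

\subsection{From $\Gamma$-spaces to Harrison complexes}

We recall the filtration of \cite{CZ}. For a field $F$ and a finite pointed set $S$, let $D(S)$
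be the groupoid of families $P=(P_s)_{s\in S^\circ}$ of finite-dimensional $F$-vector spaces,
together with a choice of direct sum for each subset of $S^\circ$. A map $f\colon S\to T$ sends
$P$ to the family $f_*P$ with $(f_*P)_t=\bigoplus_{f(s)=t}P_s$. Summands sent to the basepoint are
discarded. The nerves $ND(S)$ form Segal's $\Gamma$-space \cite{Seg74}, whose spectrum is $K(F)$.
The subspectrum $F_nK(F)$ comes from the families with $\sum_s\dim P_s\leq n$. We write $E^r(F)$
for the spectral sequence of this filtration in rational homology. It converges to $K_*(F)_\Q$.

A \emph{$\Gamma$-complex} is a functor $\Phi$ from finite pointed sets to chain complexes over
$\K$. Evaluating $\Phi$ on the simplicial circle gives a simplicial chain complex. Take its
simplicial degrees $k\geq1$, divide by degenerate elements and by shuffles, totalize, and shift
down by one. We call the result $\CH(\Phi)$. The functor $\CH$ is exact, and it preserves
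objectwise quasi-isomorphisms. We need two facts about it.
\begin{itemize}
\item[(G1)] For a $\Gamma$-space $Z$, the complex $\CH(C_*(Z;\K))$ is naturally
  quasi-isomorphic to the chain complex of the spectrum of $Z$. This is the identification, in
  characteristic zero, of the stable homotopy of a $\Gamma$-module with its Harrison homology:
  both are the derived tensor product with one fixed contravariant functor \cite{Pir00,RW02}.
\item[(G2)] An augmented algebra $A$ defines a $\Gamma$-complex $S\mapsto A^{\otimes S^\circ}$. A
  map of pointed sets acts by multiplying factors, and by applying $\epsilon$ to the factors sent
  to the basepoint. Its $\CH$ is $\Harr(A)$, via $a\mapsto a-\epsilon(a)$ on each letter. This
  identification respects filtrations.
\end{itemize}

So it suffices to compare $S\mapsto C_*(ND(S))$ with $S\mapsto A(V)^{\otimes S^\circ}$ as filtered
$\Gamma$-complexes. We do this by integrating differential forms, as in the van Est map
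(compare \cite{Dup76}).

\subsection{Spaces and forms}

For the rest of this section $F$ is a global field and $\K=\C$.

\begin{definition} \label{def:V}
  Let $V_1=F^\times\otimes\C$. For $i\geq2$, let $V_i$ be the space of complex-valued functions
  $f$ on the set of embeddings $\tau\colon F\to\C$ such that $f(\bar\tau)=(-1)^{i-1}f(\tau)$.
\end{definition}

For a function field $V_i=0$ when $i\geq2$. For a number field and $i\geq2$, the dimension of
$V_i$ is $r_1+r_2$ if $i$ is odd and $r_2$ if $i$ is even.

\begin{definition}
  Let $P\neq0$ be a finite-dimensional $F$-vector space.
  \begin{itemize}
  \item Let $X(P)$ be the manifold of families $(h_\tau)$ of positive definite Hermitian forms on
    the spaces $P\otimes_\tau\C$, subject to $h_{\bar\tau}=\overline{h_\tau}$. For a function
    field this is a point.
  \item Let $E(P)=(\det P\setminus 0)\times_{F^\times}(F^\times\otimes\R)$. This is an affine
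    space over $F^\times\otimes\R$.
  \end{itemize}
  Put $Y(P)=X(P)\times E(P)$, and let $Y(0)$ be a point. A \emph{smooth simplex} of $Y(P)$ is a
  smooth map from a simplex whose second component lies in a finite-dimensional affine subspace.
\end{definition}

The smooth singular chain complex of $Y(P)$ has the homology of a point. Orthogonal sum of forms
and multiplication of determinants give natural maps
\[\mu\colon Y(P)\times Y(Q)\to Y(P\oplus Q).\]
These are associative and unital. They are also commutative, because the sign in
$\det(P\oplus Q)\cong\det(Q\oplus P)$ vanishes in $F^\times\otimes\R$.

We define a $V_i$-valued form $\omega_i$ of degree $2i-1$ on $Y(P)$. The form $\omega_1$ is the
differential of the affine coordinate on $E(P)$. For $i\geq2$, choose a basis of $P$, put
$\theta_\tau=h_\tau^{-1}dh_\tau$, and set
\[\omega_i(\tau)=\tr\big(\theta_\tau^{2i-1}\big).\]

\begin{lemma} \label{lem:forms}
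  The forms $\omega_i$ are well defined, closed, and invariant under isomorphisms of $P$.
  Moreover:
  \begin{enumerate}
  \item $\mu^*\omega_i=\mathrm{pr}_1^*\omega_i+\mathrm{pr}_2^*\omega_i$;
  \item $\omega_i=0$ if $i>\dim P$;
  \item for $i\geq2$, the form $\omega_i$ is pulled back from the quotient of $X(P)$ by rescaling
    at each infinite place.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The assertions about $\omega_1$ are immediate, so let $i\geq2$. A change of basis conjugates
  $\theta_\tau$ by a constant matrix, which gives independence of the basis and invariance. The
  matrix $\theta_{\bar\tau}$ is conjugate to the transpose of $\theta_\tau$. Reversing the order
  of $2i-1$ one-forms gives the sign $(-1)^{i-1}$, so $\omega_i$ takes values in $V_i$. We have
  $d\theta=-\theta^2$, and positive even powers of $\theta$ have trace zero, so $\omega_i$ is
  closed.

  On an orthogonal sum $\theta$ is block diagonal, which gives (1). The Amitsur--Levitzki theorem
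  says that $\theta^{2n}=0$ for an $n\times n$ matrix of one-forms, which gives (2). Rescaling $h$
  by a function replaces $\theta$ with $\theta+\alpha$ for a scalar one-form $\alpha$. Since
  $(\theta+\alpha)^2=\theta^2$ and $\tr\theta^{2i-2}=0$, this gives (3).
\end{proof}

Each $\omega_i$ is an even element of the graded tensor product of differential forms with
$\Lambda V$. We may therefore define
\[\Omega_P=\sigma^{\dim P}\exp\Big(\sum_{i}\omega_i\Big).\]
By Lemma~\ref{lem:forms} this is a closed invariant form on $Y(P)$, with values in the rank
$\dim P$ part of $A(V)$. It satisfies
\begin{equation} \label{eq:mult}
  \mu^*\Omega_{P\oplus Q}=\mathrm{pr}_1^*\Omega_P\cdot\mathrm{pr}_2^*\Omega_Q
  \qquad\text{and}\qquad \epsilon(\Omega_P)=1.
\end{equation}
Integrating $\Omega_{F^n}$ is a $GL_n(F)$-invariant chain map on smooth chains of $Y(F^n)$. It
thus induces a map
\[\rho_n\colon H_*(GL_n(F);\C)\longrightarrow\sigma^n\,\Lambda V_{\leq n}.\]

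\subsection{The comparison}

We use the following two theorems.

\begin{theorem}[Borel--Yang \cite{BY}] \label{thm:BY}
  Let $G$ be a simply connected, almost absolutely simple group over a number field $F$. The
  restriction map $H^*_{\mathrm{cts}}(G(F\otimes\R);\R)\to H^*(G(F);\R)$ is an isomorphism.
\end{theorem}

\begin{theorem}[Harder \cite{Har77}] \label{thm:Harder}
  If $F$ is a global function field, then $H_i(SL_n(F);\Q)=0$ for all $i>0$.
\end{theorem}

Harder proves vanishing for $S$-arithmetic groups in a range which grows with $S$. The statement
above follows by taking the union over $S$.

\begin{proposition} \label{prop:rho}
  The map $\rho_n$ is an isomorphism for every $n$.
\end{proposition}

\begin{proof}
  Let $n\geq1$. The multiplication map $SL_n(F)\times F^\times\to GL_n(F)$ has finite kernel. Its
  image is normal, with quotient the torsion abelian group $F^\times/(F^\times)^n$. Hence
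  \[H_*(GL_n(F);\C)\cong H_*(SL_n(F);\C)_{F^\times}\otimes\Lambda V_1 .\]
  The group $SL_n(F)$ acts trivially on $E(F^n)$. A scalar $\lambda$ translates $E(F^n)$ by
  $\lambda^n$, and it acts trivially on the quotient in Lemma~\ref{lem:forms}(3). So $\rho_n$ is a
  tensor product of two maps. The map on $\Lambda^kV_1$ is a nonzero scalar. The other is the map
  \[H_*(SL_n(F);\C)_{F^\times}\longrightarrow\Lambda(V_2\oplus\cdots\oplus V_n)\]
  given by pairing with the van Est classes of products of the forms $\omega_i(\tau)$. For a
  function field both sides are $\C$, by Theorem~\ref{thm:Harder}.

  For a number field, Theorem~\ref{thm:BY} identifies $H^*(SL_n(F);\C)$ with the tensor product,
  over the infinite places, of the algebras of invariant forms on the symmetric spaces of $SL_n$.
  These algebras are classical \cite{Bor74,GHV}. At a complex place one has the exterior algebra
  on the forms $\tr\theta^{2i-1}$ with $2\leq i\leq n$. At a real place one has the exterior
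  algebra on those with $i$ odd, together with an Euler class of square zero when $n$ is even.

  An element of $F^\times$ fixes the trace forms, and multiplies the Euler class at a real place by
  its sign there. All patterns of signs occur, by weak approximation. The $F^\times$-invariants
  therefore form the exterior algebra on the trace forms. This is dual to
  $\Lambda(V_2\oplus\cdots\oplus V_n)$ under the pairing above.
\end{proof}

\begin{theorem} \label{thm:formal}
  The filtered $\Gamma$-complexes $S\mapsto C_*(ND(S);\C)$ and $S\mapsto A(V)^{\otimes S^\circ}$
  are joined by a zig-zag of filtered quasi-isomorphisms. The zig-zag is compatible with finite
  extensions of $F$.
\end{theorem}

\begin{proof}
  For $P\in D(S)$ put $Y(P)=\prod_{s\in S^\circ}Y(P_s)$. A map $f\colon S\to T$ induces a map
  $Y(P)\to Y(f_*P)$, which applies $\mu$ along the fibers of $f$ and forgets the factors sent to
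  the basepoint. These maps are natural in $P$. They are compatible with composition, because $\mu$
  is associative, commutative and unital.

  Let $\Phi(S)$ be the homotopy colimit over $P\in D(S)$ of the smooth singular chain complexes of
  $Y(P)$, formed with the bar construction. Then $\Phi$ is a $\Gamma$-complex, filtered by
  $\sum_s\dim P_s$. Collapsing each $Y(P)$ to a point gives a filtered quasi-isomorphism
  $\Phi\to C_*(ND)$.

  Define $\beta\colon\Phi(S)\to A(V)^{\otimes S^\circ}$ to be zero in positive bar degree. In bar
  degree zero, let it send a smooth simplex $c$ of $Y(P)$ to
  \[\int_c\;\bigotimes_{s\in S^\circ}\mathrm{pr}_s^*\,\Omega_{P_s}.\]
  The integrand is closed and is invariant under isomorphisms of $P$, so $\beta$ is a chain map.
  Each factor of the integrand is even, so $\beta$ commutes with permutations of $S^\circ$. The two
  identities \eqref{eq:mult} say that it commutes with merging two elements and with sending an
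  element to the basepoint. Since $\Omega_0=1$, it commutes with injections. Thus $\beta$ is a map
  of $\Gamma$-complexes.

  For fixed $S$, both sides are direct sums indexed by the tuple of ranks $(n_s)$, and $\beta$
  respects this decomposition. On the homology of each summand it is $\bigotimes_s\rho_{n_s}$, by
  the K\"unneth theorem. So $\beta$ is a filtered quasi-isomorphism by
  Proposition~\ref{prop:rho}.

  A finite extension $F\subseteq F'$ gives maps $Y(P)\to Y(P\otimes_FF')$ which commute with $\mu$.
  It also gives a map $V(F)\to V(F')$, defined by inclusion on $V_1$ and by pulling back functions
  on the other $V_i$. The pullback of $\Omega_{P\otimes F'}$ is the image of $\Omega_P$ under this
  map. This proves the last assertion.
\end{proof}

\section{Applications} \label{sec:applications}

\subsection{Global fields}

\begin{theorem} \label{thm:global}
  Let $F$ be a global field, and let $V$ be as in Definition~\ref{def:V}. Then
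  $V_i\cong K_{2i-1}(F)\otimes\C$, and for all $r\geq1$
  \[E^r(F)\otimes\C\cong\C\sigma\oplus V_{<r}\oplus\Lie(\Lambda^+V_{\geq r}),
    \qquad d^r=0\oplus0\oplus\partial_r.\]
  These isomorphisms are compatible with finite extensions of $F$.
\end{theorem}

\begin{proof}
  By (G1), (G2) and Theorem~\ref{thm:formal}, the filtered chain complex of $K(F)$ is filtered
  quasi-isomorphic to $\Harr(A(V))$. Now apply Lemma~\ref{lem:sigma} and
  Theorem~\ref{thm:height}. The abutment is $\C\sigma\oplus V$, which identifies $V_i$.
\end{proof}

For a global function field the spectral sequence collapses at $E^2=\Q\sigma\oplus F^\times_\Q$, so
the stable rank conjecture holds for these fields. For number fields we now read off the rows.

\begin{definition} \label{def:rows}
  The cochain complex $\Gamma_F(w)$ has $\Gamma_F(w)^i=E^1_{w-i+1,\,2w-i}(F)$, with differential
  $d^1$. It is the row $t=w$ in the coordinates of \cite{CZ}.
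\end{definition}

\begin{corollary} \label{cor:rows}
  Let $F$ be a number field and $w\geq2$.
  \begin{enumerate}
  \item Every nonzero element of $K_{2w-1}(F)_\Q$ comes from $F_wK(F)$, and none comes from
    $F_{w-1}K(F)$.
  \item $H^1(\Gamma_F(w))\otimes\C$ is the rank $w$ part of $\Lie(V_{\geq2})$.
  \item $H^i(\Gamma_F(w))=0$ for $i\leq0$ and for $i=2,3$. For every $i\geq33$ it is nonzero for
    infinitely many $w$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  Part (1) is the description of $E^\infty$. For the rest we use
  \[E^2\otimes\C=\C\sigma\oplus V_1\oplus\Lie(\Lambda^+V_{\geq2}).\]
  The first two summands lie in the rows $w=0$ and $w=1$.

  Define the \emph{defect} of a monomial $a$ to be $\deg a+1-2\operatorname{rank}a$. This is the
  total degree of the factors which remain when one factor of maximal rank is removed. A word of
  rank $n$, whose letters have total defect $\delta$, has degree $2n-1+\delta$. It therefore
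  contributes to $H^{1+\delta}(\Gamma_F(n+\delta))$.

  A letter in $\Lambda^+V_{\geq2}$ has defect $0$ if it lies in $V_{\geq2}$, and otherwise it has
  defect at least $3$. This gives (2) and the vanishing in (3).

  Finally, $V_j\neq0$ for every odd $j$. So there are letters of defect $5$ and of defect $9$ in
  every sufficiently large odd rank. Every integer $\delta\geq32$ is a sum of fives and nines, and
  a word whose letters are distinct basis elements is nonzero in $\Lie$. This completes (3).
\end{proof}

Part (2) concerns the line $d=2n-1$, and should be compared with the description of that line in
\cite{KRS-num}.

\begin{example}
  For $F=\Q$ the space $V_{\geq2}$ has one generator $x_j$ in each odd rank $j\geq3$. So
  $\dim H^1(\Gamma_\Q(w))$ is the dimension of the weight $w$ part of the free Lie algebra on
  generators of weights $3,5,7,\ldots$. This is asymptotic to $\lambda^w/w$, where
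  $\lambda=1.32\ldots$ is the real root of $\lambda^3=\lambda+1$. Motivic cohomology has dimension
  at most one. The differentials include
  \[d^j[x_j|x_k]=\pm[x_jx_k]\qquad(j<k).\]
  The first of these is a $d^3$ from $E^3_{8,15}$ to $E^3_{5,14}$.
\end{example}

\begin{example}
  If $r_2\geq2$, then $d^2$ maps the two-letter words on $V_2$, in rank $4$ and degree $7$, onto
  $\Lambda^2V_2$, in rank $2$ and degree $6$. This is the differential of Kupers and Sierra
  \cite{KS}.
\end{example}

\subsection{Fields of characteristic zero}

For a commutative ring $B$, block sum makes $\coprod_nGL_n(B)$ and $\coprod_nO_n(B)$ into permutative
groupoids. Here $O_n$ is the group of the form $x_1^2+\cdots+x_n^2$. Their rank spectral sequences are
functors of $B$ which commute with filtered colimits. For a field the first is $E^r(B)$. For a real
closed field $k$ every inner product space has an orthonormal basis, so the second is the spectral
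sequence $E^r(\Inn_k)$ of \cite{CZ}.

\begin{lemma} \label{lem:retract}
  Let $k\subseteq k'$ be an extension of algebraically closed fields, or of real closed fields. For
  either groupoid, the map of spectral sequences induced by $k\to k'$ is injective on every page.
\end{lemma}

\begin{proof}
  The field $k'$ is the filtered union of its finitely generated $k$-subalgebras $B$. Each $B$ admits
  a $k$-algebra map to $k$, by the Nullstellensatz or by the Artin--Lang theorem. So each map induced
  by $k\to B$ is split injective, and a filtered colimit of injections is injective.
\end{proof}

\begin{theorem} \label{thm:char0}
  Let $F_0$ be a number field contained in a field $F$. Then $E^r(F_0)\to E^r(F)$ is injective for
  every $r\geq1$. Consequently $d^r\neq0$ on $E^r(F)$ for every odd $r$, and for every $r\geq1$ if
  $F_0$ is not totally real.
\end{theorem}

\begin{proof}
  For a finite extension $F_0\subseteq F_1$ the map $V(F_0)\to V(F_1)$ is injective. By
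  Theorem~\ref{thm:global} and Corollary~\ref{cor:height}(2), so is $E^r(F_0)\to E^r(F_1)$. Passing to
  the colimit and applying Lemma~\ref{lem:retract}, we find that the composite
  \[E^r(F_0)\to E^r(\overline\Q)\to E^r(\overline F)\]
  is injective. It factors through $E^r(F)$, which proves the first assertion.

  The space $V_{\geq r}(F_0)$ is infinite-dimensional for all $r$. The space $V_r(F_0)$ is nonzero for
  odd $r$, and for all $r$ when $F_0$ has a complex place. By Corollary~\ref{cor:height}(1), $d^r$ is
  nonzero for $F_0$ in these cases. By injectivity it is nonzero for $F$.
\end{proof}

\subsection{Inner product spaces}

Let $k_0$ be the field of real algebraic numbers. In this subsection homology has rational
coefficients.

\begin{lemma} \label{lem:orth}
  Let $n\geq1$, and suppose that $H_d(O_n(k_0),O_{n-1}(k_0))\neq0$. Then $3(d+1)\geq4n$, and equality
  is possible only for $(n,d)=(3,3)$. The space $N=H_3(O_3(k_0),O_2(k_0))$ is infinite-dimensional.
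\end{lemma}

\begin{proof}
  Since $k_0$ is a union of number fields, it suffices to prove the bounds for a number field $F$.

  The groups $O_0(F)$ and $O_1(F)$ are finite, so there is no relative homology for $n=1$. A
  reflection acts on the abelian group $SO_2(F)$ by inversion. Hence
  \[H_*(O_2(F))=\Lambda^{\mathrm{even}}(SO_2(F)\otimes\Q),\]
  and the relative homology for $n=2$ starts in degree $2$.

  Let $n\geq3$. Apply Theorem~\ref{thm:BY} to $\mathrm{Spin}_n$, or to its two simple factors when
  $n=4$. This group is compact at every real place, so only the complex places contribute. Each of
  them contributes the cohomology of the compact group $SO(n)$. That is an exterior algebra on classes
  $p_j$ of degree $4j-1$ for $0<2j<n$, together with a class $e$ of degree $n-1$ when $n$ is even
  \cite{GHV}.

  The map $\mathrm{Spin}_n(F)\to SO_n(F)$ has finite kernel, and its cokernel is a torsion abelian
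  group. The group $O_n(F)$ fixes the classes $p_j$, and multiplies every $e$ by the determinant. So
  $H^*(O_n(F);\R)$ is spanned by the monomials containing an even number of classes $e$. Under
  restriction to $O_{n-1}(F)$, the class $p_j$ maps to $p_j$ if $2j<n-1$. The remaining $p_j$, if there
  is one, and the classes $e$ map to zero.

  If $n\geq4$ is even, restriction is therefore surjective, and its kernel lies in degrees at least
  $2n-2$. If $n\geq5$ is odd, its kernel lies in degrees at least $2n-3$ and its cokernel lies in
  degrees at least $2n-4$. In both cases the relative homology vanishes for $d<2n-3$, and
  $3(2n-2)>4n$.

  For $n=3$ we have $H_1(O_3(F))=H_2(O_3(F))=H_1(O_2(F))=0$. So the relative homology starts in degree
  $3$. It also follows that $N$ surjects onto $H_2(O_2(k_0))=\Lambda^2(SO_2(k_0)\otimes\Q)$. This space
  is infinite-dimensional, because $SO_2(\Q)\cong\Q(i)^\times/\Q^\times$ has infinite rank.
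\end{proof}

\begin{theorem} \label{thm:inn}
  We have $E^1_{n,d}(\Inn_{k_0})=0$ for $n\geq2$ and $d<\frac43n-1$. For $m\geq1$, the group
  $E^1_{3m,4m-1}(\Inn_{k_0})$ is the space of words of length $m$ in $\Lie(N)$. For every real closed
  field $k$, the group $E^1_{3m,4m-1}(\Inn_k)$ is nonzero.
\end{theorem}

\begin{proof}
  The $E^1$-page is the homology of the derived indecomposables of the rank-graded $E_\infty$-algebra
  $\bigoplus_nC_*(O_n(k_0))$; see \cite[Remark 13.30]{GKRW-cell} and \cite[Appendix A.2]{CZ}. Over $\Q$
  we may replace this algebra by a commutative differential graded algebra $C$, augmented by projection
  to rank $0$. Then $E^1=H_*\Harr(C)$.

  Let $\sigma$ be a cycle in rank $1$ representing the class of a point. Put $C'=C\otimes\Lambda(\eta)$,
  where $\eta$ has rank $1$, degree $1$ and boundary $\sigma$. Adjoining one free generator in rank $1$
  changes Harrison homology only in rank $1$. So $E^1_{n,d}=H_{n,d}\Harr(C')$ for $n\geq2$. By
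  construction
  \[H_{n,d}(C')=H_d(O_n(k_0),O_{n-1}(k_0))\qquad(n\geq1).\]

  Filtering $\Harr(C')$ by word length gives a spectral sequence with first page
  $\Lie(H_*(\bar C'))$. It converges, since word length is bounded in each rank. The quantity
  $3(d+1)-4n$ is additive over the letters of a word. By Lemma~\ref{lem:orth} it is nonnegative for every
  letter, and it is zero only for letters in $N$. This proves the vanishing statement. It also shows that
  on the line $3(d+1)=4n$ the first page is $\Lie(N)$. These classes support no differentials, because
  the targets lie below the line.

  It remains to see that they are not hit. Replace $C'$ by a minimal model. Since $C'$ has no homology in
  rank $1$, the model has no generators in rank $1$, and its generators in rank $3$ and degree $3$ form a
  copy of $N$. Killing all other generators and all products gives a map to the square-zero algebra
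  $\Q\oplus N$. It is a chain map because the differential of a minimal model is decomposable. The induced
  map of word length spectral sequences is the identity of $\Lie(N)$ on the line, and the spectral sequence
  of $\Q\oplus N$ has no differentials. Hence no nonzero element of $\Lie(N)$ is a boundary.

  The space $N[1]$ is infinite-dimensional and lies in even degree, so $\Lie(N)$ contains nonzero words of
  every length. Every real closed field contains $k_0$, and Lemma~\ref{lem:retract} gives the last
  assertion.
\end{proof}

In the notation of \cite{CZ}, the last assertion says that $H_m(O(3m);DO_{3m})\neq0$ for all $m\geq1$.
Our proof of the vanishing line uses the arithmetic of $k_0$, and we do not know whether that is
necessary.

\begin{question}
  Is $E^1_{n,d}(\Inn_k)=0$ for $n\geq2$ and $d<\frac43n-1$ when $k$ is an arbitrary real closed field,
  for instance $k=\R$?
\end{question}

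\end{document}
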